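# A Nearly Maximal Quantum Speedup from One Round of Parallel Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

This study determines how large a speedup a quantum query algorithm can achieve *without adaptivity*. Simon's problem and Forrelation are solved by one round of parallel quantum queries, and they require about $\sqrt N$ classical queries on inputs of $N$ bits. The published separations with exponent above $1/2$ for decision problems use several rounds. We show that one round suffices for every exponent below $1$. For every $\varepsilon>0$, we give an explicit partial Boolean function that is computed by one round of $(\log N)^{O(1/\varepsilon^2)}$ quantum queries, whereas every adaptive randomized algorithm needs $N^{1-\varepsilon}$ queries. First, we use the $N$ input bits to represent a function on about $N^3$ points. Next, we prove a gluing theorem for sparse sets, which shows that classical queries cannot detect a period of this function. Lastly, we detect the period by Fourier sampling. Consequently, the classical simulation of bounded-round algorithms conjectured by Girish, Sinha, Tal, and Wu cannot hold with polynomial dependence on the number of parallel queries, for any number of rounds.

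## 1 Introduction

*Query complexity* is the main setting in which quantum speedups can be proved unconditionally. An algorithm decides a property of an $N$-bit input and pays only for accessing the input. This study concerns *partial Boolean functions*, that is, decision problems with a promise.

The largest speedup is known when quantum queries can be made sequentially. An algorithm with $r$ quantum queries can be simulated with $O_r(N^{1-1/(2r)})$ classical queries (Bravyi et al., 2021). Conversely, $O_\varepsilon(1)$ quantum queries can replace $N^{1-\varepsilon}$ classical ones (Bansal & Sinha, 2021; Sherstov et al., 2023). In these separations, the number of *rounds* grows as $\varepsilon$ decreases.

Many basic quantum algorithms, however, are *non-adaptive*: they make all their queries in one parallel round. Examples are Simon's algorithm (Simon, 1997) and the algorithm for Forrelation (Aaronson & Ambainis, 2018). To our knowledge, no decision problem solved by $\mathrm{polylog}(N)$ non-adaptive quantum queries has a published classical lower bound with exponent above $1/2$.

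Girish et al. (2024) propose that this barrier is real. They conjecture that $r$ rounds of $t$ parallel queries can be simulated with $\widetilde O_{t,r}(N^{1-1/(2r)})$ classical queries. As evidence, they prove that such algorithms obey the Fourier growth bounds of decision trees of depth $\mathrm{poly}(t)\,N^{1-1/(2r)}$.

We show that there is no such barrier for efficient algorithms. One round of $\mathrm{polylog}(N)$ queries, together with $\mathrm{polylog}(N)$ other operations, can replace $N^{1-\varepsilon}$ classical queries. Since $N$ classical queries always suffice, the optimal exponent for non-adaptive quantum speedups is $1$.

Intuitively, detecting a period of a function on $M$ points takes about $\sqrt M$ classical evaluations, so we would like $M$ to exceed $N^2$. We therefore store the function in compressed form: each value is the parity of polylogarithmically many input bits. A quantum algorithm can read such a parity in one round. The difficulty is that a classical algorithm reads individual input bits. A few bits might reveal the parity of a very large set of function values, and this could expose the period. We construct a compression in which every parity revealed by few bits is also a parity of few function values.

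The construction combines three known tools: period finding by Fourier sampling (Simon, 1997), hashing by table lookups along an expander (Siegel, 2004), and the lossless expanders of Kalev & Ta-Shma (2022). The new ingredient is a gluing theorem. It uses the fact that these expanders can be realized by commuting differential operators.

**Contributions.** Our results are as follows:

- We define an explicit decision problem, Compressed Period (Section 2).
- We prove that its sparse parities have sparse explanations (Section 3).
- We deduce a lower bound of $N^{1-\varepsilon}$ for adaptive randomized algorithms (Section 4).
- We solve the problem with one round of polylogarithmically many quantum queries (Section 5).
- We show that entanglement between the parallel queries is necessary for such a separation (Section 6.3).

## 2 Problem Setting

This section defines the computational models and then the problem that separates them.

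### 2.1 Classical and Parallel Quantum Queries

For a partial Boolean function $f$ on $\{0,1\}^N$, let $\mathrm R(f)$ be the least number of queries with which an adaptive randomized algorithm computes $f$ with error at most $1/3$ on every promised input.

A quantum query is the operator $O_x|i\rangle=(-1)^{x_i}|i\rangle$ for $i\in\{0,1,\dots,N\}$, where $x_0:=0$. A *one-round algorithm with $t$ queries* prepares a state that does not depend on $x$, applies $O_x^{\otimes t}\otimes I$, and performs a measurement that does not depend on $x$. This is the model of Girish et al. (2024) with $r=1$.

### 2.2 Compressed Oracles

Fix integers $m\ge k\ge 6$. The constant $k$ controls the exponent, and $m$ tends to infinity. Let

$$
n:=3km,\qquad h:=2k,\qquad L:=n^{(k^2-5k)m},
$$

and let $q$ be the least prime above $n^k$, so that $n^k<q\le 2n^k$.

For $0\le i\le h+2$, let $V_i$ be the space of homogeneous polynomials of degree $n-im-1$ in $\mathbb F_q[X,Z]$. Thus, $\dim V_i=(3k-i)m$. For $y\in\mathbb F_q$, define

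$$
\pi_y:=(\partial_Z+y\,\partial_X)^m .
$$

This linear operator maps each $V_i$ into $V_{i+1}$. The operators have constant coefficients, so $\pi_y\pi_z=\pi_z\pi_y$. For a tuple $\mathbf y=(y_1,\dots,y_l)$, we write $\pi_{\mathbf y}:=\pi_{y_1}\cdots\pi_{y_l}$.

The input bits are indexed by the set of *cells*

$$
\Omega:=\mathbb F_q^h\times V_h,\qquad N:=|\Omega|=q^{km+2k}.
$$

Each point $c\in V_0$ is assigned the $q^h$ cells

$$
C(c):=\{(\mathbf y,\pi_{\mathbf y}c):\mathbf y\in\mathbb F_q^h\}.
$$

An input $x\in\mathbb F_2^\Omega$ represents the function $F_x:V_0\to\mathbb F_2$ given by

$$
F_x(c):=\sum_{\omega\in C(c)}x_\omega \pmod 2 .
$$

Its domain has $q^n=N^{3-o(1)}$ points.

### 2.3 The Compressed Period Problem

For $s\in V_0$, let $\rho_x(s):=\mathbb E_{c\in V_0}\big[(-1)^{F_x(c)+F_x(c+s)}\big]$.

**Definition 2.1 (Compressed Period).** The partial function $\mathrm{CP}_{k,m}$ is

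$$
\mathrm{CP}_{k,m}(x):=\begin{cases}1&\text{if }\rho_x(s)=1\text{ for some }s\neq0,\\ 0&\text{if }\rho_x(s)\le 1/3\text{ for every }s\ne0.\end{cases}
$$

## 3 Sparse Parities of a Compressed Oracle

This section describes what a small set of cells can reveal about $F_x$.

We identify sets with their indicator vectors over $\mathbb F_2$ and write $\oplus$ for symmetric difference. For $\mu\subseteq V_0$, let $C(\mu):=\bigoplus_{c\in\mu}C(c)$. The parity of $F_x$ on $\mu$ equals the parity of $x$ on $C(\mu)$.

A point $a$ of a set $A$ is *isolated in $A$ under* a map $\pi$ if no other point of $A$ has the same image.

**Lemma 3.1 (Isolation).** *Let $A\subseteq V_i$ with $|A|\le L$, and let $i+l\le h+2$. For uniform $\mathbf y\in\mathbb F_q^l$, the expected number of points that are not isolated in $A$ under $\pi_{\mathbf y}$ is at most $2l|A|/n$.*

This lemma is a form of the expansion theorem of Kalev & Ta-Shma (2022). Appendix A gives a complete proof.

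For $Q\subseteq\Omega$, define the set of points *covered* by $Q$ as

$$
\Lambda(Q):=\{c\in V_0:\ |C(c)\cap Q|\ge q^h/2\}.
$$

**Lemma 3.2 (Covered points).**

*(a) If $\nu\subseteq V_0$ and $1\le|\nu|\le L$, then more than half of the points of $\nu$ lie in $\Lambda(C(\nu))$. In particular, $C(\nu)\ne\emptyset$.*

*(b) If $|Q|<L$, then $|\Lambda(Q)|\le|Q|$.*

The proof is also in Appendix A. Lemma 3.2(a) controls only small sets $\nu$. The map $C$ has a very large kernel, so $C(\mu)$ can be small when $\mu$ is large. The next theorem shows that large sets create no additional short parities.

**Theorem 3.3 (Sparse lifting).** *Let $\mu\subseteq V_0$ be any set with $|C(\mu)|\le L/q^h$. Then there is a set $\nu\subseteq V_0$ such that*

$$
C(\nu)=C(\mu)\qquad\text{and}\qquad|\nu|\le q^h\,|C(\mu)|.
$$

We prove this theorem in Appendix B, by gluing small subsets of $V_{i+1}$ into a small subset of $V_i$ for $i=h-1,\dots,0$.

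## 4 Classical Lower Bound

This section bounds the advantage of adaptive randomized algorithms. For $s\ne0$, let

$$
Y_s:=\{x\in\mathbb F_2^\Omega:\ F_x(c+s)=F_x(c)\ \text{ for all }c\in V_0\},
$$

which is a linear subspace. We consider two input distributions:

- $\mathcal D_1$ draws a uniform $s\neq 0$ and then a uniform $x\in Y_s$.
- $\mathcal D_0$ is uniform on $\mathrm{CP}_{k,m}^{-1}(0)$.

**Theorem 4.1.** *Let $K:=\lfloor L/q^{h+1}\rfloor$. For every randomized algorithm that makes at most $K$ adaptive queries, the acceptance probabilities under $\mathcal D_0$ and $\mathcal D_1$ differ by at most $1/N$. Hence, for fixed $k$ and $m\to\infty$,*

$$
\mathrm R(\mathrm{CP}_{k,m})>K=N^{1-5/k-o(1)}.
$$

The proof is in Appendix C. It shows that the answers on a set $Q$ of at most $K$ cells are exactly uniform, unless two points of $\Lambda(Q)$ differ by a multiple of $s$. There are at most $K^2$ pairs of covered points and $N^{3-o(1)}$ possible directions for $s$, so this event is rare.

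## 5 One-Round Quantum Algorithm

We define the algorithm in Section 5.1 and state the separation in Section 5.2.

### 5.1 Parallel Fourier Sampling

The algorithm has a *query phase* and a *decision phase*. We identify $V_0$ with $\mathbb F_q^n$ through the coefficients of a polynomial.

**Query phase.** The addresses in $C(c)$ depend only on $c$. We can therefore compute them before the queries and erase them afterwards without further access to $x$. The signs returned by the queries multiply to $(-1)^{F_x(c)}$.

**Decision phase.** As in Simon's algorithm, a period confines all Fourier samples to a hyperplane. We test for this by Gaussian elimination.

> **Algorithm 1.** Run Steps 1–4 in parallel on $T:=\lceil n\log_2q\rceil+2$ independent sets of registers.
>
> 1. Prepare $q^{-n/2}\sum_{c\in V_0}|c\rangle\bigotimes_{\mathbf y\in\mathbb F_q^h}|\mathbf y,\pi_{\mathbf y}c\rangle$.
> 2. Apply $O_x$ to each of the $q^h$ address registers.
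> 3. Erase the address registers, which leaves $q^{-n/2}\sum_c(-1)^{F_x(c)}|c\rangle$.
> 4. Apply the Fourier transform over $\mathbb F_q^n$ and measure.
>
> Output $1$ if and only if the $T$ outcomes do not span $\mathbb F_q^n$.

### 5.2 Correctness and Separation

**Theorem 5.1.** *Algorithm 1 makes one round of $t=Tq^h=O_k\big((\log N)^{2k^2+1}\big)$ queries. It outputs $1$ with probability $1$ if $\mathrm{CP}_{k,m}(x)=1$, and with probability at most $1/4$ if $\mathrm{CP}_{k,m}(x)=0$. Its other operations are $\mathrm{poly}(t)$ arithmetic operations and Fourier transforms over $\mathbb F_q$.*

Theorems 4.1 and 5.1 give our main result.

**Theorem 5.2 (Main theorem).** *For every $\varepsilon\in(0,1)$ and all sufficiently large $N$, there is an explicit partial Boolean function $f$ on $N$ bits such that*

1. *$f$ is computed, with one-sided error at most $1/4$, by one round of $(\log N)^{O(1/\varepsilon^2)}$ parallel quantum queries, and*
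2. *$\mathrm R(f)\ge N^{1-\varepsilon}$.*

Both theorems are proved in Appendix D.

## 6 Related Work and Discussion

This section compares our result with earlier work and discusses its consequences.

### 6.1 Related Work

Simon (1997) and Aaronson & Ambainis (2018) obtain classical lower bounds of $\widetilde\Omega(\sqrt N)$ for problems with non-adaptive quantum algorithms. With several rounds, Tal (2020) reaches the exponent $2/3-\varepsilon$, and Bansal & Sinha (2021) and Sherstov et al. (2023) reach $1-\varepsilon$. The algorithms for higher-order Forrelation cannot be parallelized: Girish et al. (2024) show that $2r$-fold Forrelation requires $\widetilde\Omega(N^{1-1/r})$ non-adaptive quantum queries. These multi-round separations are proved through Fourier growth, whereas our proof uses exact independence of the queried bits.

Montanaro (2010) shows that non-adaptive quantum algorithms gain at most a constant factor for total functions, so the promise in Theorem 5.2 is necessary. Carolan et al. (2024) compare parallel quantum algorithms with parallel classical ones. Our classical algorithms are fully adaptive. Blanc et al. (2026) simulate constant-round quantum algorithms on most inputs. This is consistent with our result, because almost all inputs are $0$-inputs of Compressed Period. Yamakawa & Zhandry (2024) obtain a non-adaptive speedup for a search problem. They also query along the symbols of a codeword and limit classical algorithms by list recovery, which is the role of Lemma 3.2(b).

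Adding table entries along an expander is the construction of highly independent hash functions due to Siegel (2004); see also Thorup (2013). Lemma 3.2(a) is the standard argument for their independence. Our setting also requires that the tables be compatible with translations, and that the adversary be allowed to read them.

The expander comes from Kalev & Ta-Shma (2022), who build on Guruswami et al. (2009) and Kopparty (2015). Our gluing lemma is a local-to-global statement in the spirit of agreement testing (see, e.g., Dinur et al., 2017). Its greedy step resembles the bit-flipping decoder of Sipser & Spielman (1996).

### 6.2 Classical Simulation of Bounded-Round Algorithms

Theorem 5.2 implies that any polynomial saving over reading the whole input has a large price in $t$.

**Corollary 6.1.** *Fix $\delta\in(0,1)$. Suppose that $\mathrm R(f)\le B(t)\,N^{1-\delta}$ for every partial function $f$ on $N$ bits that is computed with error at most $1/3$ by one round of $t$ queries. Then $B(t)\ge\exp\big(t^{\Omega(\delta^2)}\big)$ for all sufficiently large $t$.*

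The proof is in Appendix D. A one-round algorithm is also an $r$-round algorithm. Therefore, a simulation of $r$ rounds with $\mathrm{poly}(t,\log N)\,N^{1-1/(2r)}$ queries is impossible for every $r\ge1$.

Girish et al. (2024) leave the dependence on $t$ unspecified in their conjecture. Our result rules out polynomial and quasipolynomial dependence. It makes no claim about the regime where $t$ is fixed and $N\to\infty$.

### 6.3 Unentangled Queries

Algorithm 1 chooses the addresses of its queries jointly. If they are chosen independently, the conjectured one-round simulation does hold, with polynomial dependence on $t$.

**Proposition 6.2.** *Suppose that a one-round algorithm starts from a state $\psi_1\otimes\dots\otimes\psi_t$, where $\psi_j$ is a state of the $j$-th address register and its own workspace. The final measurement is arbitrary. Then, for $\delta\in(0,1)$, the acceptance probability can be estimated within $\delta$, with probability at least $2/3$, from $O(t^2\sqrt N/\delta^2)$ non-adaptive classical queries.*

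The proof, in Appendix E, applies importance sampling to each register, in the manner of Bravyi et al. (2021).

## 7 Conclusion

We constructed a decision problem that is solved by one round of polylogarithmically many quantum queries and requires $N^{1-\varepsilon}$ classical queries. Thus, efficient quantum algorithms attain the optimal exponent of speedup without adaptivity. The classical lower bound rests on a compressed oracle whose short parities all come from small sets of function values. It remains open whether one round of $O_\varepsilon(\log N)$ queries suffices for the same separation.

## Impact Statement

This work is theoretical and concerns the query model. We do not foresee direct societal consequences.

## References

- Aaronson, S. and Ambainis, A. Forrelation: A problem that optimally separates quantum from classical computing. *SIAM J. Comput.*, 2018.
- Bansal, N. and Sinha, M. $k$-Forrelation optimally separates quantum and classical query complexity. *STOC*, 2021.
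- Blanc, G., Docter, J., Strassle, C., and Tan, L.-Y. Quantum speedups require structure or depth. arXiv:2608.19158, 2026.
- Bravyi, S., Gosset, D., Grier, D., and Schaeffer, L. Classical algorithms for Forrelation. arXiv:2102.06963, 2021.
- Carolan, J., Gilani, A. S., and Vempati, M. Quantum advantage and lower bounds in parallel query complexity. arXiv:2410.02665, 2024.
- Dinur, I., Filmus, Y., and Harsha, P. Agreement tests on graphs and hypergraphs. arXiv:1711.09426, 2017.
- Girish, U., Sinha, M., Tal, A., and Wu, K. The power of adaptivity in quantum query algorithms. *STOC*, 2024. arXiv:2311.16057.
- Guruswami, V., Umans, C., and Vadhan, S. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *J. ACM*, 2009.
- Kalev, I. and Ta-Shma, A. Unbalanced expanders from multiplicity codes. *RANDOM*, 2022.
- Kopparty, S. List-decoding multiplicity codes. *Theory of Computing*, 2015.
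- Montanaro, A. Nonadaptive quantum query complexity. *Inform. Process. Lett.*, 2010.
- Sherstov, A. A., Storozhenko, A. A., and Wu, P. An optimal separation of randomized and quantum query complexity. *SIAM J. Comput.*, 2023.
- Siegel, A. On universal classes of extremely random constant-time hash functions. *SIAM J. Comput.*, 2004.
- Simon, D. R. On the power of quantum computation. *SIAM J. Comput.*, 1997.
- Sipser, M. and Spielman, D. A. Expander codes. *IEEE Trans. Inform. Theory*, 1996.
- Tal, A. Towards optimal separations between quantum and randomized query complexities. *FOCS*, 2020.
- Thorup, M. Simple tabulation, fast expanders, double tabulation, and high independence. *FOCS*, 2013.
- Yamakawa, T. and Zhandry, M. Verifiable quantum advantage without structure. *J. ACM*, 2024.

## A Proofs of Lemmas 3.1 and 3.2

### A.1 Properties of the Operators

**Lemma A.1.** *Let $y,z\in\mathbb F_q$ be distinct.*

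*(a) For $i\le h+1$, the map $\pi_y:V_i\to V_{i+1}$ is onto. Its kernel has dimension $m$ and consists of the multiples of $(X-yZ)^{\dim V_{i+1}}$ in $V_i$.*

*(b) For $i\le h$, if $v\in V_i$ and $\pi_yv=\pi_zv=0$, then $v=0$.*

*(c) For $i<h$, if $a,b\in V_{i+1}$ and $\pi_za=\pi_yb$, then some $c\in V_i$ satisfies $\pi_yc=a$ and $\pi_zc=b$.*

*Proof.* Let $d=\dim V_i$, so that $d\le n<q$.

(a) The polynomials $(X-yZ)^lZ^{d-1-l}$ with $0\le l<d$ form a basis of $V_i$. The derivation $\partial_Z+y\partial_X$ sends $X-yZ$ to $0$ and $Z$ to $1$. Hence, $\pi_y$ annihilates the basis elements with $l\ge d-m$. Since $d<q$, it sends the others to nonzero multiples of the corresponding basis elements of $V_{i+1}$.

(b) By (a), $v$ is divisible by $(X-yZ)^{d-m}(X-zZ)^{d-m}$. This product has degree $2(d-m)>d-1$, because $d\ge km\ge2m$.

(c) Choose $c_0$ with $\pi_yc_0=a$. Then $\pi_y(b-\pi_zc_0)=\pi_yb-\pi_za=0$. By commutativity and (b), $\pi_z$ maps the kernel of $\pi_y$ in $V_i$ injectively into the kernel of $\pi_y$ in $V_{i+1}$. Both kernels have dimension $m$, so this map is onto. Thus, some $c_1\in V_i$ satisfies $\pi_yc_1=0$ and $\pi_zc_1=b-\pi_zc_0$. Take $c=c_0+c_1$. ∎

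### A.2 Expansion

The next lemma and its proof follow Kalev & Ta-Shma (2022).

**Lemma A.2.** *Let $\sigma\le d$ and $w$ be positive integers with $d\sigma w<q$. Let $A$ be a set of polynomials in $\mathbb F_q[X]$ of degree less than $d$, and suppose that $q|A|<w^\sigma$. Write $J_yf:=(f(y),f'(y),\dots,f^{(\sigma-1)}(y))$. Then*

$$
\sum_{y\in\mathbb F_q}|J_y(A)|\ge(q-d\sigma w)\,|A|.
$$

*Proof.* We may assume that $A\ne\emptyset$. There are fewer than $w^\sigma$ vectors $J_yf$ with $y\in\mathbb F_q$ and $f\in A$. Hence, some nonzero polynomial $P_0(U_0,\dots,U_{\sigma-1})$, of degree less than $w$ in each variable, vanishes on all of them.

As long as $P_i$ is nonconstant, let $P_{i+1}$ be its derivative with respect to the variable of highest index that occurs in it. This derivative is nonzero because $w<q$. The sequence therefore ends with a nonzero constant.

For $f\in A$, let $P_i[f]:=P_i(f,f',\dots,f^{(\sigma-1)})\in\mathbb F_q[X]$. Its degree is less than $d\sigma w<q$. Since $P_0[f]$ vanishes on $\mathbb F_q$, it is the zero polynomial. Let $i(f)$ be the least $i$ with $P_{i+1}[f]\ne0$. Call $y$ *regular* for $f$ if $P_{i(f)+1}[f](y)\ne0$. Each $f$ has at least $q-d\sigma w$ regular points. It therefore suffices to show that $J_y$ is injective on the polynomials for which $y$ is regular.

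Suppose that $y$ is regular for $f$ and $g$, that $J_yf=J_yg$, and that $f\neq g$. The number $i(f)+1$ is the least index whose polynomial is nonzero at $J_yf$, and likewise for $g$. Hence, $i(f)=i(g)=:i$.

Let $U_j$ be the variable of highest index in $P_i$. By telescoping,

$$
P_i(U)-P_i(U')=\sum_{l\le j}(U_l-U'_l)\,G_l(U,U')
$$

for polynomials $G_l$ with $G_l(U,U)=\partial P_i/\partial U_l$. Substituting the derivatives of $f$ and $g$ gives

$$
0=P_i[f]-P_i[g]=\sum_{l\le j}(f-g)^{(l)}\,H_l ,
$$

where $H_l\in\mathbb F_q[X]$ and $H_j(y)=P_{i+1}(J_yf)\ne0$.

Let $e$ be the order of vanishing of $f-g$ at $y$. Then $j<\sigma\le e<q$, so $(f-g)^{(l)}$ vanishes to order exactly $e-l$ for $l\le j$. The term with $l=j$ vanishes to order exactly $e-j$, and all other terms vanish to higher order. The sum is then nonzero, which is a contradiction. ∎

### A.3 Proof of Lemma 3.1

Let $i\le h+1$, and let $A\subseteq V_i$ with $|A|\le L$. Set $d=\dim V_i$, $\sigma=\dim V_{i+1}\ge(k-2)m$, and $w=n^{k-3}$. Then

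$$
d\sigma w\le n^{k-1}<q/n,\qquad w^\sigma\ge n^{(k-3)(k-2)m}=n^{6m}L>qL.
$$

Setting $Z=1$ identifies $V_i$ with the polynomials of degree less than $d$. By Lemma A.1(a), the linear maps $\pi_y$ and $J_y$ have the same kernel. Lemma A.2 therefore gives

$$
\mathbb E_y|\pi_y(A)|\ge(1-1/n)|A|.
$$

Images of $A$ also have size at most $L$. Applying this bound $l$ times yields $\mathbb E_{\mathbf y}|\pi_{\mathbf y}(A)|\ge(1-l/n)|A|$.

A fiber of size $p\ge2$ satisfies $p\le2(p-1)$. Hence, the number of non-isolated points is at most $2(|A|-|\pi_{\mathbf y}(A)|)$. Taking expectations proves the lemma. ∎

### A.4 Proof of Lemma 3.2

We use Lemma 3.1 with $i=0$ and $l=h$, noting that $2h/n=4/(3m)<1/4$.

(a) By Markov's inequality, fewer than half of the points of $\nu$ are non-isolated for more than half of the tuples $\mathbf y$. If $c$ is isolated in $\nu$ under $\pi_{\mathbf y}$, then $(\mathbf y,\pi_{\mathbf y}c)\in C(\nu)$. All the remaining points therefore lie in $\Lambda(C(\nu))$.

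(b) Suppose not, and choose $A\subseteq\Lambda(Q)$ with $|A|=|Q|+1\le L$. At least $|A|q^h/2$ pairs $(c,\mathbf y)\in A\times\mathbb F_q^h$ satisfy $(\mathbf y,\pi_{\mathbf y}c)\in Q$. In at most $|A|q^h/4$ of these pairs, $c$ is not isolated in $A$ under $\pi_{\mathbf y}$. The other pairs give distinct cells. Thus, $|Q|\ge|A|q^h/4\ge|A|$, which is a contradiction. ∎

## B Proof of Theorem 3.3

For a map $\pi$ and a set $\mu$, let $\pi_*\mu$ be the set of points with an odd number of preimages in $\mu$. This operation is $\mathbb F_2$-linear and satisfies $(\pi\pi')_*=\pi_*\pi'_*$. If $a$ is isolated in $\mu$ under $\pi$, then $\pi a\in\pi_*\mu$. In this notation,

$$
C(\mu)=\{(\mathbf y,a):\ a\in(\pi_{\mathbf y})_*\mu\}. \tag{1}
$$

### B.1 Gluing One Level

**Lemma B.1 (Gluing).** *Let $0\le i<h$. Let $\mu_y\subseteq V_{i+1}$, for $y\in\mathbb F_q$, be sets of total size $S:=\sum_y|\mu_y|\le L$ such that*

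$$
(\pi_z)_*\mu_y=(\pi_y)_*\mu_z\qquad\text{for all }y,z\in\mathbb F_q. \tag{2}
$$

*Then there is a set $\nu\subseteq V_i$ with $|\nu|\le S$ and $(\pi_y)_*\nu=\mu_y$ for every $y$.*

*Proof.* We use induction on $S$. If $S=0$, take $\nu=\emptyset$. Now let $S>0$. In Steps 1–3, we find a point $c\in V_i$ such that $\pi_uc\in\mu_u$ for more than half of all $u\in\mathbb F_q$.

**Step 1: counting collisions.** Fix a triple $(y,z,u)\in\mathbb F_q^3$. Map

$$
\mu_y\ \text{ by }\ \pi_z\pi_u,\qquad \mu_z\ \text{ by }\ \pi_y\pi_u,\qquad \mu_u\ \text{ by }\ \pi_y\pi_z
$$

into $V_{i+3}$. Call a point of $V_{i+3}$ *crowded* for this triple if it has at least two preimages in at least one of the three sets.

Consider the points $a\in\mu_y$ whose image is crowded. Such a point is either non-isolated in $\mu_y$, or it is isolated and shares its image with a non-isolated point of $\mu_z$ or $\mu_u$. Distinct isolated points have distinct images. Hence, the number of such $a$ is at most the sum of the numbers of non-isolated points in the three sets.

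We sum this bound over all triples. Lemma 3.1 applies with $l=2$ because $i+3\le h+2$. It shows that each of the three terms contributes at most $4Sq^2/n$.

There are $Sq^2$ tuples $(y,a,z,u)$ with $a\in\mu_y$. Call such a tuple *good* if $y\ne z$ and $\pi_z\pi_ua$ is not crowded for $(y,z,u)$. The fraction of tuples that are not good is at most $1/q+12/n$, which is less than $1/2$ because $n\ge108$. We can therefore fix $(y,a,z)$ such that $(y,a,z,u)$ is good for more than half of all $u$. We call these values of $u$ good. In particular, $y\neq z$.

**Step 2: constructing the point.** For a good $u$, the point $a$ is isolated in $\mu_y$ under $\pi_u\pi_z$, and hence under $\pi_z$. By (2),

$$
\pi_za\in(\pi_z)_*\mu_y=(\pi_y)_*\mu_z.
$$

Fix $b\in\mu_z$ with $\pi_yb=\pi_za$. By Lemma A.1(c), there is $c\in V_i$ with $\pi_yc=a$ and $\pi_zc=b$. The points $b$ and $c$ do not depend on $u$.

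**Step 3: checking the other projections.** Let $u$ be good. The point $e:=\pi_z\pi_ua=\pi_y\pi_ub$ is not crowded. Thus, $a$ is isolated in $\mu_y$ under $\pi_u$, and $b$ is isolated in $\mu_z$ under $\pi_u$. By (2),

$$
\pi_ua\in(\pi_y)_*\mu_u\qquad\text{and}\qquad\pi_ub\in(\pi_z)_*\mu_u.
$$

Choose $v,v'\in\mu_u$ with $\pi_yv=\pi_ua$ and $\pi_zv'=\pi_ub$. Both points are sent to $e$ by $\pi_y\pi_z$. Since $e$ is not crowded, $v=v'$. It follows that

$$
\pi_y(v-\pi_uc)=\pi_ua-\pi_ua=0,\qquad\pi_z(v-\pi_uc)=\pi_ub-\pi_ub=0.
$$

Lemma A.1(b) now gives $\pi_uc=v\in\mu_u$.

**Step 4: induction.** Let $\mu'_u:=\mu_u\oplus\{\pi_uc\}$ for every $u\in\mathbb F_q$. This family satisfies (2) because the operators commute. More than half of the sets lose one point, and the others gain one, so the total size is at most $S-1$. The induction hypothesis gives a set $\nu'$ for this family. Then $\nu:=\nu'\oplus\{c\}$ has the required properties. ∎

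### B.2 Gluing All Levels

*Proof of Theorem 3.3.* Let $S_0:=|C(\mu)|$. Since the operators commute, $\pi_I:=\prod_{y\in I}\pi_y$ is well defined for a multiset $I$ of field elements. We write $I+y$ for the multiset with one more copy of $y$.

For $|I|=h$, let $\nu_I:=(\pi_I)_*\mu$. By (1), $|\nu_I|\le S_0$. By downward induction on $|I|$, we construct sets $\nu_I\subseteq V_{|I|}$ for all $|I|<h$ such that

$$
|\nu_I|\le q^{h-|I|}S_0\qquad\text{and}\qquad(\pi_y)_*\nu_I=\nu_{I+y}\quad\text{for all }y. \tag{3}
$$

Fix $I$ with $|I|<h$, and consider the family $(\nu_{I+y})_{y\in\mathbb F_q}$. Its total size is at most $q^{h-|I|}S_0\le L$. It also satisfies (2):

- If $|I|=h-1$, both sides of (2) equal $(\pi_{I+y+z})_*\mu$.
- If $|I|<h-1$, both sides equal $\nu_{I+y+z}$, by (3) for $I+y$ and $I+z$.

Lemma B.1 therefore provides $\nu_I$.

Let $\nu:=\nu_\emptyset$. Then $|\nu|\le q^hS_0$. Applying (3) $h$ times shows that $(\pi_I)_*\nu=(\pi_I)_*\mu$ whenever $|I|=h$. By (1), $C(\nu)=C(\mu)$. ∎

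## C Proof of Theorem 4.1

Let $\mathcal U$ be the uniform distribution on $\mathbb F_2^\Omega$. We compare both $\mathcal D_1$ and $\mathcal D_0$ with $\mathcal U$.

For $s\neq0$, an *$s$-line* is a coset of $\mathbb F_q\,s$ in $V_0$. We say that $Q\subseteq\Omega$ *exposes* $s$ if some $s$-line contains two distinct points of $\Lambda(Q)$.

**Step 1: exact uniformity.** Suppose that $|Q|\le K$ and that $Q$ does not expose $s$. We show that the restriction to $Q$ of a uniform $x\in Y_s$ is uniform on $\mathbb F_2^Q$.

If it is not, then $Y_s^\perp$ contains a nonempty set $W\subseteq Q$. The space $Y_s^\perp$ is spanned by the sets $C(\{c,c+s\})$. Hence, $W=C(\mu)$ for a set $\mu$ that meets every $s$-line in an even number of points. By Theorem 3.3, we also have $W=C(\nu)$ with

$$
1\le|\nu|\le q^hK\le L/q.
$$

We claim that $\nu$ also meets every $s$-line in an even number of points. For $v\in V_0$, let $\tau_v$ act on $V_0$ by $c\mapsto c+v$ and on $\Omega$ by $(\mathbf y,a)\mapsto(\mathbf y,a+\pi_{\mathbf y}v)$. Then $C(\tau_vA)=\tau_vC(A)$ for every $A\subseteq V_0$. Define

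$$
\overline A:=\bigoplus_{\lambda\in\mathbb F_q}\tau_{\lambda s}A .
$$

This set is the union of the $s$-lines that meet $A$ in an odd number of points. In particular, $\overline\mu=\emptyset$, and so

$$
C(\overline\nu)=\bigoplus_{\lambda\in\mathbb F_q}\tau_{\lambda s}W=C(\overline\mu)=\emptyset .
$$

Since $|\overline\nu|\le q|\nu|\le L$, Lemma 3.2(a) forces $\overline\nu=\emptyset$. This proves the claim.

We can therefore partition $\nu$ into pairs, each contained in an $s$-line. By Lemma 3.2(a), more than half of the points of $\nu$ lie in $\Lambda(W)\subseteq\Lambda(Q)$. Some pair then has both points in $\Lambda(Q)$. Thus, $Q$ exposes $s$, which is a contradiction.

**Step 2: probability of exposure.** Fix $Q$ with $|Q|\le K$. By Lemma 3.2(b), $|\Lambda(Q)|\le K$. Each pair of distinct points lies on an $s$-line for exactly $q-1$ nonzero vectors $s$. Hence,

$$
\Pr_{s\neq0}[Q\text{ exposes }s]\le\binom K2\frac{q-1}{q^n-1}\le K^2q^{1-n}.
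$$

Since $L\le q^{(k-5)m}$, the right-hand side is at most $q^{-km-10m-4k-1}\le1/(2N)$.

**Step 3: adaptive algorithms.** Consider a deterministic decision tree of depth at most $K$ that never repeats a query. A leaf $\ell$ specifies a set $Q_\ell$ of cells and their values. By Steps 1 and 2,

$$
\Pr_{\mathcal D_1}[\ell]\ge\Big(1-\frac1{2N}\Big)2^{-|Q_\ell|}=\Big(1-\frac1{2N}\Big)\Pr_{\mathcal U}[\ell].
$$

The two distributions on leaves are therefore within total variation distance $1/(2N)$. By averaging, the acceptance probabilities of any randomized algorithm with at most $K$ queries under $\mathcal D_1$ and $\mathcal U$ differ by at most $1/(2N)$.

**Step 4: uniform inputs satisfy the promise.** Let $x\sim\mathcal U$, fix $s\ne0$, and put $\chi_c:=(-1)^{F_x(c)+F_x(c+s)}$.

Let $A\subseteq V_0$ with $1\le|A|\le4$. The product $\prod_{c\in A}\chi_c$ is the sign given by the parity of $x$ on $C(A\oplus\tau_sA)$. The set $A\oplus\tau_sA$ has at most $8\le L$ points. It is nonempty because every $\tau_s$-invariant set has size divisible by $q>4$. By Lemma 3.2(a), $C(A\oplus\tau_sA)\ne\emptyset$, so the product has mean zero.

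In the expansion of $\mathbb E[\rho_x(s)^4]$, only the terms whose four indices match in pairs remain. Hence, $\mathbb E[\rho_x(s)^4]\le3q^{-2n}$. Markov's inequality and a union bound over $s$ give

$$
\Pr_{\mathcal U}\big[\rho_x(s)>1/3\text{ for some }s\ne0\big]\le243\,q^{-n}\le\frac1{2N}.
$$

Thus, $\mathcal D_0$ is well defined and is within total variation distance $1/(2N)$ of $\mathcal U$.

**Conclusion.** Steps 3 and 4 bound the difference of the acceptance probabilities by $1/N$. An algorithm with error at most $1/3$ would have a difference of at least $1/3$, so $\mathrm R(\mathrm{CP}_{k,m})>K$. For fixed $k$ and $m\to\infty$,

$$
\log N=(1+o(1))\,k^2m\log n,\qquad\log K=(1+o(1))\,(k^2-5k)\,m\log n. \tag{4}
$$

Therefore, $K=N^{1-5/k-o(1)}$. ∎

## D Proofs of Theorems 5.1 and 5.2 and Corollary 6.1

*Proof of Theorem 5.1.* Let $\zeta:=e^{2\pi \mathrm i/q}$. Step 4 of the algorithm returns $\xi\in\mathbb F_q^n$ with probability $\big|\mathbb E_c[(-1)^{F_x(c)}\zeta^{\xi\cdot c}]\big|^2$. By orthogonality of characters, $\mathbb E[\zeta^{\xi\cdot v}]=\rho_x(v)$ for every $v$. Hence,

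$$
\Pr[\xi\cdot s=0]=\frac1q\sum_{\lambda\in\mathbb F_q}\rho_x(\lambda s).
$$

Suppose that $\rho_x(s)=1$ for some $s\ne0$. Since $q$ is prime, every $\lambda s$ is then a period of $F_x$. All outcomes are orthogonal to $s$, and the algorithm outputs $1$.

Suppose instead that $\mathrm{CP}_{k,m}(x)=0$. Then $\Pr[\xi\cdot s=0]\le1/q+1/3\le1/2$ for every $s\ne0$. The outcomes fail to span only if they are all orthogonal to some $s\ne0$. This has probability at most $q^n2^{-T}\le1/4$.

Finally, $n\log_2q\le3\log_2N$ and $n\le\log_2N$. Thus, $T=O(\log N)$ and $q^h\le2^{2k}(\log_2N)^{2k^2}$. Each address is a fixed linear function of $c$. The remaining operations are $O(Tn)$ Fourier transforms over $\mathbb F_q$ and one Gaussian elimination. ∎

*Proof of Theorem 5.2.* Let $k:=\lceil6/\varepsilon\rceil$, so that $5/k<\varepsilon$. Let $N_m$ be the input length of $\mathrm{CP}_{k,m}$. By (4), $\log N_{m+1}/\log N_m\to1$.

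Given a large $N$, take the largest $m$ with $N_m\le N$, and pad the input with ignored bits. Then $N_m=N^{1-o(1)}$. Theorem 4.1 gives $\mathrm R(f)\ge N^{1-5/k-o(1)}\ge N^{1-\varepsilon}$. By Theorem 5.1, one round of at most $(\log N)^{2k^2+2}$ quantum queries suffices for large $N$. ∎

*Proof of Corollary 6.1.* Apply Theorem 5.2 with $\varepsilon=\delta/2$. It uses at most $(\ln N)^\alpha$ queries for some $\alpha=O(1/\delta^2)$. Given a large $t$, let $N:=\lfloor\exp(t^{1/\alpha})\rfloor$. Then $N^{1-\delta/2}\le B(t)N^{1-\delta}$. Hence, $B(t)\ge N^{\delta/2}\ge\exp(t^{1/(2\alpha)})$ for all sufficiently large $t$. ∎

## E Proof of Proposition 6.2

Write $\psi_j=\sum_i\sqrt{p_j(i)}\,e_{j,i}$, where $p_j$ is a distribution on $\{0,\dots,N\}$ and $e_{j,i}$ is a unit vector whose address register is $|i\rangle$. After the queries, the state is $\phi=\bigotimes_j\phi_j$, where $\phi_j=\sum_i(-1)^{x_i}\sqrt{p_j(i)}\,e_{j,i}$. The acceptance probability is $\phi^\dagger M\phi$ for some $0\preceq M\preceq I$.

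For each $j$, draw $b$ independent indices $i_1,\dots,i_b$ from $p_j$, query them, and form

$$
u_j:=\frac1b\sum_{l=1}^b\frac{(-1)^{x_{i_l}}}{\sqrt{p_j(i_l)}}\,e_{j,i_l}.
$$

Then $\mathbb E[u_j]=\phi_j$ and $\mathbb E[u_ju_j^\dagger]\preceq\phi_j\phi_j^\dagger+\Pi_j/b$. Here, $\Pi_j$ is the projector onto the span of the vectors $e_{j,i}$ with $p_j(i)>0$, and its rank is at most $N+1$.

Let $u:=\bigotimes_ju_j$, with independent factors, and let $v$ be an independent copy of $u$. The estimator $u^\dagger Mv$ uses $2tb$ queries and has mean $\phi^\dagger M\phi$. Moreover,

$$
\Sigma:=\mathbb E[uu^\dagger]\preceq\sum_{A\subseteq[t]}b^{-|A|}P_A,\qquad P_A:=\bigotimes_{j\in A}\Pi_j\otimes\bigotimes_{j\notin A}\phi_j\phi_j^\dagger .
$$

Each $P_A$ is a projector of rank at most $(N+1)^{|A|}$. Therefore,

$$
\operatorname{Tr}(MP_AMP_{A'})\le(N+1)^{\min(|A|,|A'|)}\le(N+1)^{(|A|+|A'|)/2}.
$$

We have $\mathbb E|u^\dagger Mv|^2=\operatorname{Tr}(M\Sigma M\Sigma)$, and this trace is monotone in each positive semidefinite argument. The term with $A=A'=\emptyset$ equals $(\phi^\dagger M\phi)^2$. Summing the other terms gives

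$$
\operatorname{Var}(u^\dagger Mv)\le\Big(1+\frac{\sqrt{N+1}}b\Big)^{2t}-1.
$$

For $b=\lceil12t\sqrt{N+1}/\delta^2\rceil$, the right-hand side is at most $e^{\delta^2/6}-1\le\delta^2/3$. By Chebyshev's inequality, the real part of the estimator is within $\delta$ of the acceptance probability with probability at least $2/3$. ∎
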